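\documentclass[a4paper,11pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}\newcommand{\sK}{\mathsf K}\newcommand{\sZ}{\mathsf Z}
\newcommand{\sL}{\mathsf L}\newcommand{\hH}{\widehat H}
\newcommand{\OC}{\mathrm{OC}}\newcommand{\CO}{\mathrm{CO}}\newcommand{\CM}{\mathrm{CM}}
\newcommand{\HH}{\mathrm{HH}}\newcommand{\THH}{\mathrm{THH}}\newcommand{\Gr}{\mathrm{Gr}}
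\newcommand{\dR}{\mathrm{dR}}\newcommand{\ev}{\mathrm{ev}}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\DM}{\mathrm{DM}^{\mathrm{eff}}}\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tpi}{2\pi\sqrt{-1}}

\title[Homological mirror symmetry and the Gamma conjecture]{Homological mirror symmetry implies the Gamma conjecture for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Calabi--Yau threefold whose relative Fukaya category is equivalent to the derived category of a family $Y$ of Calabi--Yau threefolds over $\Q$.
We prove the mirror symmetric Gamma conjecture with rational coefficients for this pair.
In particular, the coefficient of $\zeta(3)$ in the limit periods of $Y$ is given by the Euler characteristic of $X$.
No toric or tropical description of $X$ or $Y$ is assumed.
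We also obtain the $p$-adic Gamma conjecture for almost all $p$.
The main step takes place modulo $p$: the cyclotomic Frobenius satisfies a duplication formula, which we evaluate in the Fukaya category by counting maps from the curve $y^2=x^p+1$.
\end{abstract}

\maketitle

\section{Introduction}

The Gamma class of a complex manifold $X$ with Chern roots $h_i$ is $\widehat\Gamma_X=\prod_i\Gamma(1+h_i)$.
For a Calabi--Yau threefold it equals
\[
\widehat\Gamma_X=1-\zeta(2)c_2(X)-\zeta(3)c_3(X).
\]
The last term was first seen in the periods of the mirror quintic \cite{COGP}.
Work of Hosono \cite{Ho}, Iritani \cite{Ir09} and Katzarkov--Kontsevich--Pantev \cite{KKP} led to the following general prediction.

\begin{conjecture}[{\cite[Conjecture A]{AGIS}}]\label{cj}
Let a Calabi--Yau manifold $(X,\omega)$ be mirror to a degenerating family $\{Y_t\}$.
The coordinate $t$ and the volume form $\Omega_t$ can be normalized so that
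\begin{equation}\label{eq:gamma}
\int_{C_t(E)}\Omega_t=\int_X t^{-\omega}\cdot\widehat\Gamma_X\cdot(\tpi)^{\deg/2}\ch(E)+O(t^\epsilon)
\end{equation}
for some $\epsilon>0$, where $C_t(E)$ is the cycle mirror to a coherent sheaf $E$.
\end{conjecture}

For threefolds, the version with rational coefficients says that the right-hand sides of \eqref{eq:gamma}, for $E\in K^0(X)\otimes\Q$, are exactly the asymptotics of the periods of rational cycles.

Iritani proved formulas of this kind for toric complete intersections \cite{Ir11}.
Abouzaid--Ganatra--Iritani--Sheridan \cite{AGIS} and Yamamoto \cite{Ya24,Ya26} derived them for toric hypersurfaces by decomposing the cycles tropically.
These proofs start from equations for $Y_t$, and the Gamma function comes out of an explicit integral.

In this article we deduce the formula from mirror symmetry itself.
Ganatra--Perutz--Sheridan showed that homological mirror symmetry identifies the Gauss--Manin connection of $Y$ with the quantum connection of $X$ \cite{GPS,GS}.
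This does not determine the term $\zeta(3)c_3(X)$.
Indeed, for every $a\in\C$, cup product with $1+a[\pt]$ preserves the quantum connection, its Hodge filtration and its pairing.
We recover the missing constant from the Fukaya category by using curves of higher genus and coefficients modulo $p$.

\subsection{Mirror pairs}

A \emph{Calabi--Yau threefold} is a smooth projective threefold with trivial canonical bundle and $H^1(\cO)=H^2(\cO)=0$.
Let $X$ be one over $\C$, and put $r=b_2(X)$ and $H=H^{\ev}(X,\Q)$.

We use the $\Z$-graded relative Fukaya category of Perutz--Sheridan \cite{PS}.
It depends on a normal crossings divisor, a Liouville domain $X^\circ$ in its complement, and a cone $\mathrm{Nef}\subset H^2(X,X^\circ;\R)$ whose interior consists of ample classes.
Its coefficient ring is the completed monoid ring $\Z[[\mathrm{NE}]]$ of the dual monoid, with monomials $T^\beta$.

On the other side, let $\overline S$ be a smooth $r$-dimensional variety over $\Q$, with functions $z_1,\dots,z_r$ that are local coordinates at a point $o\in\overline S(\Q)$.
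Let $Y\to S=\{z_1\cdots z_r\neq0\}$ be a smooth projective family of Calabi--Yau threefolds.

\begin{definition}\label{df}
We call $(X,Y)$ a \emph{homological mirror pair} if the following exist.
\begin{enumerate}
\item Integral classes $\omega_1,\dots,\omega_r\in\mathrm{Nef}$, with sum in the interior, whose images form a basis of $H^2(X,\Q)$.
\item An integer $N\geq1$ and a continuous homomorphism (the mirror map)
\[
\Z[[\mathrm{NE}]]\to\Z[1/N][[z_1,\dots,z_r]],\qquad T^\beta\mapsto\prod_iz_i^{\omega_i(\beta)}\cdot(1+O(z)).
\]
\item Finitely many Lagrangian branes with bounding cochains over $\Z[1/N][[z_1,\dots,z_r]]$, whose $A_\infty$ category $\cA$ becomes Morita equivalent to the base change of $\Perf(Y)$ after $z_1\cdots z_r$ is inverted.
\end{enumerate}
\end{definition}

This formulation is modelled on \cite{GHHPS}.
When $r=1$, an equivalence over $\Q((z))$ suffices in (3); see Section \ref{sc:end}.

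\subsection{Periods}

\begin{theorem}\label{th:main}
Let $(X,Y)$ be a homological mirror pair.
There are constants $\gamma_1,\dots,\gamma_r>0$, a holomorphic volume form $\Omega$ on the fibers near $o$, and a flat isomorphism
\[
C\colon K^0(X)\otimes\Q\to H_3(Y_z,\Q)\qquad(z\in\R_{>0}^r\text{ small})
\]
with the following property.
For any $a_1,\dots,a_r>0$, formula \eqref{eq:gamma} holds for all $E$ as $t\to+0$ along $z_i=\gamma_it^{a_i}$, with $\omega=\sum_ia_i\omega_i$.
\end{theorem}

To speak of the cycle mirror to a given sheaf, one needs mirror symmetry in the opposite direction.
That equivalence is expected to preserve pairings, to exchange line bundles with monodromy, and to send $\cO_X$ to a real locus.
These three properties are enough.

\begin{corollary}\label{cr:cycles}
Let $(X,Y)$ be a homological mirror pair, and let $C'\colon K^0(X)\otimes\Q\to H_3(Y_z,\Q)$ be a flat isomorphism over small $z\in\R_{>0}^r$.
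Suppose that
\begin{enumerate}
\item $C'$ takes the Euler pairing to a multiple of the intersection pairing,
\item $C'$ takes the tensor product with a line bundle of class $-\omega_i$ to the monodromy around $z_i=0$, and
\item $C'(\cO_X)$ is invariant up to sign under complex conjugation.
\end{enumerate}
Then \eqref{eq:gamma} holds for the cycles $C'(E)$, after $\Omega$ is multiplied by a constant.
\end{corollary}

Theorem \ref{th:main} does not determine the integral lattice $H_3(Y_z,\Z)$.
Nor does it show that $\gamma_i=1$, which is expected but is not required by Conjecture \ref{cj}.
We make no claim in dimensions above three.

\subsection{The limiting Frobenius}

The results of \cite{GPS,GS} identify $H$ with the fiber at $o$ of the canonical extension of $H^3_{\dR}(Y/S)$, so that the residue along $z_i=0$ is cup product with $-\omega_i$.
For almost all primes $p$, the crystalline Frobenius for the lift $z_i\mapsto z_i^p$ specializes to an automorphism $\Phi_p$ of $H\otimes\Q_p$.
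Define a $p$-integral class $g_p\in H\otimes\Q_p$ by
\[
\int_Xg_p\cup v=p^{j-3}\int_X\Phi_p(v)\qquad(v\in H^{2j}(X,\Q)).
\]
Let $B_k$ denote the Bernoulli numbers.

\begin{theorem}\label{th:modp}
There are constants $\eta_p\in\F_p^\times$, depending only on $p$, with the following property.
For every homological mirror pair and almost all $p$, there is $b_p\in H^2(X,\Z_p)$ such that
\[
g_p\equiv\pm\exp\Bigl(b_p+\eta_p\frac{B_{p-3}}{3}c_3(X)\Bigr)\pmod p.
\]
\end{theorem}

This congruence is the core of the article.
To pass from it to Theorem \ref{th:main}, we show that a single rational number $c$ gives both the coefficient of $\zeta(3)$ in the periods and the corresponding entry of every $\Phi_p$.
That step uses limit motives, as proposed by Kim--Yang \cite{KY}.
The outcome is $(c-\chi(X))B_{p-3}\equiv0\pmod p$ for almost all $p$.
We then apply the following recent theorem.

\begin{theorem}[Bachmann \cite{Ba}]\label{th:B}
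There are infinitely many primes $p$ that do not divide the numerator of $B_{p-3}$.
\end{theorem}

Once $c=\chi(X)$ is known, the congruence becomes an equality.
Write $\zeta_p(3)$ for the value at $3$ of the Kubota--Leopoldt $L$-function of the inverse square of the Teichm\"uller character.

\begin{corollary}\label{cr:padic}
For a homological mirror pair and almost all $p$, there is $b_p\in H^2(X,\Q_p)$ such that
\[
\Phi_p=\pm\exp\bigl(b_p+\zeta_p(3)c_3(X)\bigr)\circ p^{3-\deg/2}.
\]
\end{corollary}

This shape of $\Phi_p$ was conjectured by Candelas--de la Ossa--van Straten \cite{COS}, and is known for certain toric families \cite{Sha,BV}.
Bai--Lee--Pomerleano conjectured that the cyclotomic Frobenius of the Fukaya category sees the $p$-adic Gamma class \cite{BLP}.

Here is the idea behind Theorem \ref{th:modp}.
We write the cyclotomic Frobenius \cite{Ka,NS} as the action of a single class $\xi$ in a twisted Hochschild cohomology of $\cA^{\otimes p}$.
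Applying $\xi$ twice gives the Frobenius again, for another generator of $\Z/p$.
In the Fukaya category this composition is a count of maps from a curve of genus $(p-1)/2$ with an automorphism of order $p$.
The constant maps give an equation
\[
\alpha(u/2)=\alpha(u)^2\prod_{j=1}^{(p-1)/2}\prod_{i=1}^3\Bigl(1-\frac{h_i}{ju}\Bigr)
\]
for a rescaling $\alpha$ of $g_p$, where $u$ is the equivariant parameter.
This equation determines the coefficient of $c_3(X)$.

Equivariant open--closed maps and their relation to quantum Steenrod operations \cite{SW} were studied by Z.~Chen \cite{Ch} and Rezchikov \cite{Re}.
The genus zero case of Proposition \ref{pr:glue} is a relation of that kind.
Tate diagonals for Hochschild complexes are analyzed in \cite{La}, and the Euler class above is an equivariant form of the Chen--Ruan obstruction class \cite{CR}.

\subsection{Organization of this article}

Section \ref{sc:prel} recalls Hodge-theoretic mirror symmetry and introduces the twisted Hochschild complexes.
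Theorem \ref{th:modp} is proved in Section \ref{sc:modp}, Theorem \ref{th:main} in Section \ref{sc:main}, and the two corollaries in Section \ref{sc:cor}.

\section{Preliminaries}\label{sc:prel}

\subsection{The limit Hodge structure}\label{sc:hodge}

Fix a homological mirror pair.
Put $\Gr^i=H^{3-i}(Y,\Omega^i_{Y/S})$.
The multiplicative Hochschild--Kostant--Rosenberg isomorphism gives $\HH_{2i-3}(Y/S)=\Gr^i$, and these are all the odd Hochschild homology groups.

\begin{theorem}[\cite{GPS,GS}]\label{th:GS}
Over $\Q[[z_1,\dots,z_r]][1/z_1\cdots z_r]$, the open--closed map $\OC\colon\HH_k(\cA)\to H^{3-k}(X)$ is an isomorphism.
Its cyclic extension identifies the Gauss--Manin connection with the pull-back of the quantum connection.
\end{theorem}

The introduction of \cite{GS} states this over a Novikov field, and the underlying chain-level statements are proved there over the coefficient ring of the relative Fukaya category.

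It follows that the local monodromies are unipotent, and that $\OC$ identifies $\Gr^{3-j}$ of the completed canonical extension with $H^{2j}(X,\Q)[[z_1,\dots,z_r]]$.
The residue along $z_i=0$ becomes $\pm\omega_i\cup$, with a sign fixed by conventions.
Multiplying the identification by $(-1)^j$ if necessary, we take it to be $-\omega_i\cup$.

By the hard Lefschetz theorem for $\sum\omega_i$, the limit mixed Hodge structure is Hodge--Tate.
Its Hodge and weight filtrations therefore split each other.
This identifies the fiber of the canonical extension at $o$ with $H$, where $H^{2j}$ has weight $6-2j$.
Hard Lefschetz also shows that $H^2$ generates the algebra $H$.

Let $\Omega$ generate $F^3$ of the canonical extension, with value $1\in H$ at $o$.
By the nilpotent orbit theorem, each flat cycle $\gamma\in H_3(Y_z,\Q)$ determines $\pi_\gamma\in H\otimes\C$ such that
\begin{equation}\label{eq:orbit}
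\int_\gamma\Omega=\int_X\prod_iz_i^{-\omega_i}\cup\pi_\gamma+O(t^\epsilon)
\end{equation}
along the paths of Theorem \ref{th:main}.
The classes $\pi_\gamma$ form a rational structure $\sL\subset H\otimes\C$, dual to the Betti structure of the limit.

\subsection{Integral models}

Let $\overline C$ be an affine neighborhood of $o$ in the curve $z_1=\dots=z_r=:z$, on which $z$ is \'etale and vanishes only at $o$.
Put $C=\overline C\setminus\{o\}$.
From now on we restrict $Y$ and $\cA$ to this curve.
Replacing the $z_i$ by their $m$-th roots changes none of our statements, so we may assume that $Y$ has a projective semistable model over $\overline C$.

Put $R^+=\Z[1/N][[z]]$ and $R=R^+[1/z]$.
We enlarge $N$ whenever convenient, and $p>5$ is always a prime not dividing $N$.
Thus we assume the following.
\begin{itemize}
\item The semistable model is defined over $\Z[1/N]$, with free logarithmic Hodge and de Rham cohomology.
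\item $H^*(X,\Z[1/N])$ is free, and its even part is generated by $H^2$.
\item $\OC$ is an isomorphism over $R$, and the identifications of Section \ref{sc:hodge} are defined over $R^+$.
\end{itemize}

Logarithmic crystalline cohomology \cite{HK} gives the canonical extension a Frobenius $\Phi$ over $z\mapsto z^p$.
It is regular at $z=0$, with value $\Phi_p$, and $\Phi(F^i)$ is divisible by $p^i$.
The last graded component of $\Phi/p^i$ is a $p$-linear map
\begin{equation}\label{eq:lambda}
\lambda\colon\Gr^i\to\Gr^0/p\qquad(0\le i\le3).
\end{equation}
At $z=0$ it is the functional $v\mapsto\int_Xg_p\cup v$ modulo $p$.
The weight zero part $H^6$ is the top cohomology of the dual complex, on which $\Phi_p$ acts by $\pm1$.
So the $H^0$-component of $g_p$ is $\pm1$.

\subsection{Twisted Hochschild complexes}

Let $G=\Z/p$.
For a complex with a $G$-action we write $\hH$ for its Tate cohomology.
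This is a module over $\F_p[u^{\pm1}]$, where $u\in H^2(G,\Z)$ is the Chern class of the standard character.

Let $\cA$ be a dg or $A_\infty$ category with cofibrant morphism complexes.
For $a,b\in G$, consider the following modules in $2p$ variables $L_i,L'_i$ $(i\in G)$:
\[
\Delta_a=\bigotimes_{i\in G}\cA(L_i,L'_{i+a}),\qquad\Delta'_b=\bigotimes_{i\in G}\cA(L'_{i+b},L_i).
\]
We set
\[
\sZ=\mathrm{RHom}(\Delta_0,\Delta_1),\qquad\sK_{a,b}=\Delta_a\otimes^{\mathbb L}\Delta'_b,\qquad\sK=\sK_{1,0},
\]
computed with one bar construction for each variable.
The group $G$ acts by translating indices, and evaluation gives equivariant maps
\[
\cap\colon\sZ\otimes\sK_{0,b}\to\sK_{1,b}.
\]
All of this is Morita invariant.

The complex $\sK_{0,0}$ is the $p$-th tensor power of the Hochschild complex.
The complex $\sK$ is the $p$-fold subdivided Hochschild complex, so it is the Hochschild complex with $G$ acting through the circle.

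For $a\neq b$, rename $L_i$ and $L'_{i+b}$ as $L_{i/(a-b)}$ and $L'_{i/(a-b)}$.
This identifies $\sK_{a,b}$ with $\sK$, and carries translation by $1$ to translation by $1/(a-b)$.
In this way we identify $\sK_{0,-1}$ with $\sK$, and we obtain an isomorphism
\[
\iota\colon\hH(\sK)\to\hH(\sK_{1,-1}),\qquad\iota(uy)=\frac u2\,\iota(y).
\]

For $x\in\HH_k$, let $x^{[p]}\in\hH^{-k}(\sK_{0,0})$ be its image under the Tate diagonal \cite[Section III.1]{NS}.
The Tate diagonal is multiplicative, and on a class of degree two it inserts the Euler class $-u^{p-1}$ of the reduced regular representation.
Hence there is $c_p\in\F_p^\times$ such that
\begin{equation}\label{eq:diag}
x^{[p]}=c_p\,u^{3(p-1)/2}(-u^{p-1})^{-j}\,x^{\otimes p}\qquad(x\in\HH_{3-2j}).
\end{equation}

For the category $\Perf(Y)$, the top cohomology of $\sK$ is $\HH_{-3}=\Gr^0$.
Truncation gives a map
\[
\tr\colon\hH(\sK)\to(\Gr^0/p)[u^{\pm1}].
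\]

\section{Proof of Theorem \ref{th:modp}}\label{sc:modp}

Sections \ref{sc:dup} and \ref{sc:crys} take place on $Y$, and Sections \ref{sc:oc} and \ref{sc:glue} on $X$.
We compare the two sides in Section \ref{sc:compare}.

\subsection{A duplication formula}\label{sc:dup}

Let $O$ be an \'etale $\Z_{(p)}$-algebra and $B$ a dg algebra over $O$.
Let
\[
\varphi\colon\THH(B)\to\THH(B)^{tG}\to\HH(B/O)^{tG}=\sK^{tG}
\]
be the cyclotomic Frobenius followed by linearization.

\begin{lemma}\label{lm:dup}
Suppose that $B$ is $(-n)$-connective, and that its diagonal bimodule is a retract of a finite cell bimodule with cells in degrees between $-n$ and $n$.
If $p\geq2n+4$, there is $\xi\in\hH^0(\sZ)$ with the following property.
Every $x\in\HH_k(B/O)$ with $|k|\le3$ has a lift $\tilde x\in\THH_k(B)$ such that
\[
\xi\cap x^{[p]}=\varphi(\tilde x),\qquad\xi\cap\varphi(\tilde x)=\iota\varphi(\tilde x).
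\]
\end{lemma}

\begin{proof}
Put $E=B\otimes_{\mathbb S}B^{\mathrm{op}}$ and $B^e=B\otimes_OB^{\mathrm{op}}$, and write $\overline Q$ for the base change of an $E$-module $Q$ to $B^e$.

We first lift the diagonal to $E$.
The fiber of $\Z_{(p)}\otimes_{\mathbb S}\Z_{(p)}\to\Z_{(p)}$ is $(2p-2)$-connective, and $O$ is a direct factor of $O\otimes_\Z O$.
So $E$ has a direct factor $E_0$ such that the fiber of $E_0\to B^e$ is $(2p-2-2n)$-connective.
For finite cell $E_0$-modules with cells in degrees between $-n$ and $n$, base change on mapping spectra and on tensor products therefore has $6$-connective fiber.
Consequently attaching maps and idempotents lift.
We obtain perfect left and right $E$-modules $P$, $P'$ with $\overline P\simeq B\simeq\overline{P'}$, such that the composite
\begin{equation}\label{eq:surj}
P'\otimes_EP\to\THH(B)\to\HH(B/O)
\end{equation}
is surjective on $\pi_k$ for $k\le3$.

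Let $\mathcal D$ be the idempotent-completed Verdier quotient of the category of $G$-equivariant $B^{\otimes p}$-bimodules by the induced objects.
The mapping spectra between equivariant bimodules in $\mathcal D$ are $\mathrm{RHom}(-,-)^{tG}$.
Define
\[
N_a\colon\Perf(E)\to\mathcal D,\qquad N_a(Q)=\bigotimes_{i\in G}\overline Q(L_i,L'_{i+a}).
\]
These functors are exact, since the cross terms in the $p$-th power of an extension are induced (cf.~\cite[Proposition III.1.1]{NS}).
On an exterior product $Q=Q_1\boxtimes Q_2$ we have
\[
N_a(Q)=\bigotimes_iQ_1(L_i)\otimes\bigotimes_iQ_2(L'_i),
\]
naturally in $Q_1$ and $Q_2$, and this does not depend on $a$.
Exact functors on $\Perf(E)=\Perf(B)\otimes\Perf(B^{\mathrm{op}})$ are the same as biexact functors on the product.
Hence there are natural equivalences $\theta_a\colon N_0\simeq N_a$.
In the same way we get $\theta'_b\colon N'_0\simeq N'_b$ for right modules.
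We define $\xi=\theta_1(P)\in\hH^0(\sZ)$.

Consider the natural maps
\[
\varphi_{a,b}\colon Q'\otimes_EQ\longrightarrow(N'_0Q'\otimes N_0Q)^{tG}\xrightarrow{\theta'_b\otimes\theta_a}(N'_bQ'\otimes N_aQ)^{tG},
\]
where the first arrow is base change followed by the Tate diagonal.
For $Q=P$ and $Q'=P'$ we have $\varphi_{1,b}=\xi\cap\varphi_{0,b}$ by definition.
In view of \eqref{eq:surj}, it remains to check two statements.

(i) For $a\neq b$, renaming the variables carries $\varphi_{a,b}$ to $\varphi_{1,0}$.
It suffices to check this naturally on exterior products.
There $Q'\otimes_EQ=U_1\otimes U_2$, where $U_i$ is the tensor product of $Q_i$ and $Q_i'$ over $B$.
The map $\varphi_{a,b}$ is the product of the Tate diagonals of $U_1$ and $U_2$, whose tensor factors are indexed by the $L_i$ and by the $L_i'$.
A natural transformation $U\to(U^{\otimes p})^{tG}$ of spectra is determined by its value on the sphere \cite[Section III.1]{NS}.
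So the Tate diagonal is invariant under affine changes of the index, which proves (i).

(ii) The extension of $\varphi_{1,0}$ to all modules by filtered colimits equals $\varphi$ when $Q=Q'=B$.
The cyclotomic Frobenius is the case $Q=B$ of a natural map $\THH(B;Q)\to\THH(B;Q^{\otimes_Bp})^{tG}$, obtained by applying the Tate diagonal to each term of the cyclic bar construction \cite{NS,KMN}.
For $Q=Q_1\boxtimes Q_2$ the cyclic bar construction is the two-sided one, and its subdivision is its termwise $p$-th power.
The natural map is therefore the Tate diagonal of $Q_2\otimes_BQ_1$, naturally in $Q_1$ and $Q_2$.
After linearization this is $\varphi_{1,0}$ with $Q'=B$, which proves (ii).
\end{proof}

\subsection{Comparison with the crystalline Frobenius}\label{sc:crys}

\begin{lemma}\label{lm:crys}
There is $\varepsilon_p\in\F_p^\times$, depending only on $p$, with the following property.
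Let $Y_W$ be a fiber of $Y$ over $W=W(\overline\F_p)$, and let $\tilde x\in\THH_{2i-3}(Y_W;\Z_p)$ have image $x\in\Gr^i$.
Then $\tr\varphi(\tilde x)=(\varepsilon_p/u)^i\lambda(x)$.
\end{lemma}

\begin{proof}
The map $\tr\circ\varphi$ is induced by $\THH\to\THH^{tG}\to\cO^{tG}$.
By quasisyntomic descent \cite{BMS}, both $\tr\circ\varphi$ and $\lambda$ are obtained by applying $H^3$ to maps of sheaves.
It suffices to compare these maps on a $p$-torsion free quasiregular semiperfectoid ring $A$.
Put $\overline A=A/p$, and let $I\subset J$ be the kernels of the maps from $W(\overline A^\flat)$ to $A$ and to $\overline A$.

The $p$-completed derived de Rham complex of $A$ is $A_{\mathrm{crys}}(\overline A)$.
For $i\le3$, its $i$-th Hodge graded piece is the $p$-completion of $\mathrm{Sym}^i(I/I^2)$, which is also $\pi_{2i}\THH(A;\Z_p)$.
Let $\cN^i$ be the Nygaard graded pieces of $A_{\mathrm{crys}}(\overline A)$.
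By \cite[Section 8]{BMS} there are multiplicative isomorphisms $\pi_{2i}\THH(\overline A)\cong\cN^i$, under which the cyclotomic Frobenius is the divided Frobenius, up to the $i$-th power of a unit depending only on $p$.

Thus both of our maps factor through the divided Frobenius $\cN^i\to A_{\mathrm{crys}}(\overline A)/p\to\overline A$.
For $\tr\circ\varphi$, the map $\mathrm{Sym}^i(I/I^2)\to\cN^i$ is induced by $A\to\overline A$.
For $\lambda$, it is induced by the inclusion of the Hodge filtration in the Nygaard filtration.
Both are multiplicative, so we need only show that they are proportional for $i=1$.

For $i=1$ they factor through $J/J^2$.
The first does so by the isomorphism $J/J^2=\HH_2(\overline A/\Z_p)\cong\pi_2\THH(\overline A)$.
So they differ by a natural $\overline A$-linear endomorphism $\vartheta$ of $J/J^2$, defined for all quasiregular semiperfect $\overline A$.
Taking $\overline A=\F_p$ gives $\vartheta(p)=ap$ with $a\in\F_p^\times$.
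For $\overline A=\F_p[s^{1/p^\infty}]/(s)$, the module $J/J^2$ is free on $p$ and $[s]$, and naturality under rescaling $s$ gives $\vartheta[s]=a'[s]$ with $a'\in\F_p$.
For two such variables, $[s_1+s_2]-[s_1]-[s_2]$ is a nonzero multiple of $p$ in $J/J^2$, so $a'=a$.
Since $p$ and Teichm\"uller elements generate $J$, the endomorphism $\vartheta$ is the scalar $a$.
\end{proof}

We return to $\cA$ over $R$.
Let $\kappa$ be an algebraic closure of $R/p=\F_p((z))$.

\begin{proposition}\label{pr:B}
For almost all $p$, there is $\xi\in\hH^0(\sZ)\otimes_{R/p}\kappa$ such that for all $x\in\HH_{2i-3}$,
\begin{align}
\xi\cap(\xi\cap x^{[p]})&=\iota(\xi\cap x^{[p]}),\label{eq:B1}\\
\tr(\xi\cap x^{[p]})&=(\varepsilon_p/u)^i\lambda(x).\label{eq:B2}
\end{align}
\end{proposition}

\begin{proof}
Write $\Perf(Y)=\Perf(B)$ for a smooth and proper dg algebra $B$ over the model of $C$ over $\Z[1/N]$.
One integer $n$ satisfies the hypothesis of Lemma \ref{lm:dup} for all fibers of $B$ and all $p$.
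Take $p\geq2n+4$.

The Tate cohomology groups of the complexes attached to $B$ are coherent sheaves on $C_{\F_p}$.
On a dense open subset they are free and commute with specialization to $W$-points.
It suffices to impose \eqref{eq:B1} and \eqref{eq:B2} for $x$ in a basis, as both sides are $p$-linear in $x$.
This is a finite system of polynomial equations for the coordinates of $\xi$, whose coefficients are regular functions on that open subset.

Each $\overline\F_p$-point has a unique lift to $W$ at which $z$ is a Teichm\"uller element.
This lift is compatible with $z\mapsto z^p$, and is defined over an \'etale $\Z_{(p)}$-algebra.
By Lemmas \ref{lm:dup} and \ref{lm:crys}, the system is solvable at every $\overline\F_p$-point.
By Chevalley's theorem it is solvable over $\kappa$.
Flat base change to $R$ and Morita invariance finish the proof.
\end{proof}

\subsection{Twisted open--closed and closed--open maps}\label{sc:oc}

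We recall how operations are defined in \cite{PS,Sh}.
One fixes a system of divisors $V=\bigcup_qV_q$ in $X\setminus X^\circ$, and uses perturbation data that preserve every $V_q$.
We call such data \emph{adapted}.
For adapted data, every component of a stable solution has nonnegative intersection number with every $V_q$.
The data depend on the unordered set of points that map to $V$, and these points stabilize the disc bubbles.
Sphere bubbles occur in codimension at least two, and the counts are integers.
Interior inputs and outputs lie in the Morse complex $\CM$ of $X$ over $R^+$.

Let $\Sigma$ be a connected bordered surface with distinguished boundary punctures, varying in a compact family.
We count maps from $\Sigma$ with any number of further inputs on its boundary arcs, including insertions of the bounding cochains.
The ends of the one-dimensional moduli spaces come from disc bubbling on an arc, breaking at a distinguished puncture, Morse breaking, and the boundary of the family.
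The first two kinds make up the differential of a complex with one bar construction for each arc.
The transversality and compactness arguments of \cite{PS,Sh} use that the main component has boundary in $X^\circ$, and so is not contained in $V$.
They do not use its genus.
Orientations are defined by determinant lines, so that all signs are Koszul signs.

If $G$ acts on $\Sigma$, we let the data depend equivariantly on a point of a simplicial model of $EG$.
Since $G$ acts freely on $EG$, regular data can be chosen by induction on orbits of simplices.
The count is then a morphism in the derived category of $G$-complexes.
We apply this to the following discs, each with $2p$ distinguished punctures at the roots of unity and one marked point at the center.

\begin{itemize}
\item The arcs are labelled $L_0,L'_0,L_{-1},L'_{-1},\dots$ in counterclockwise order.
The punctures between $L_i$ and $L_i'$ are inputs, the others are outputs, and the center is an input.
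This defines $\CO\colon\CM\to\sZ$, of degree $3(p-1)$.
The weight of $G$ at the center is $-u$.
\item For $a\neq b$, the arcs are labelled $L_0,L'_a,L_{a-b},L'_{2a-b},\dots$.
All punctures are inputs and the center is an output.
This defines $\OC_{a,b}\colon\sK_{a,b}\to\CM$, of degree $3$.
The weight at the center is $u/(a-b)$.
\end{itemize}

We choose the data for $\OC_{1,0}$ and transport it to the other $\OC_{a,b}$ by renaming.
Then
\begin{equation}\label{eq:rename}
\OC_{0,-1}=\OC_{1,0},\qquad\OC_{1,-1}(\iota y)=\OC_{1,0}(y)|_{u\mapsto u/2}.
\end{equation}
We also put $\OC_{0,0}=\OC^{\otimes p}\colon\sK_{0,0}\to\CM^{\otimes p}$, where $\OC$ is defined by discs with two distinguished inputs.
For all the open--closed discs we choose data that do not depend on the intersection points near the center.
This is possible because those points are not needed to stabilize anything.

\subsection{A gluing formula}\label{sc:glue}

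Let $d_0\colon X\to X^p$ be the diagonal and $d_{-1}\colon X\to X$ the identity.
Put
\[
e_0=1,\qquad e_{-1}=\prod_{j=1}^{(p-1)/2}\prod_{i=1}^3(h_i-ju).
\]
The Tate cohomology groups of $\CM$ and $\CM^{\otimes p}$ are free over $\F_p[[z]][u^{\pm1}]$.
We call a class over $\F_p((z))$ \emph{integral} if it lies in one of these lattices.

\begin{proposition}\label{pr:glue}
Let $b\in\{0,-1\}$ and $\alpha\in H^{\ev}(X,\Z[1/N])$.
Let $y\in\hH^{\mathrm{odd}}(\sK_{0,b})$ be a class over $R$ such that $v=\OC_{0,b}(y)$ is integral.
Then $\OC_{1,b}(\CO(\alpha)\cap y)$ is integral, and
\[
\OC_{1,b}(\CO(\alpha)\cap y)\equiv\pm\,e_b\cup\alpha\cup d_b^*v\pmod z,
\]
with a sign independent of $\alpha$ and $y$.
\end{proposition}

\begin{proof}
Over $R$ the complex $\sK_{0,b}$ has bounded cohomology.
So in very negative degrees its Tate cohomology is, up to a shift, the cohomology of its homotopy orbits.
By periodicity we may represent $y$ by a finite cycle in $C_*(EG\times EG)\otimes_G\sK_{0,b}$.
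Choose $m$ such that $z^my$ is represented over $R^+$, and work modulo $z^{m+1}$ on a large finite skeleton of $EG\times EG$.
Only finitely many moduli spaces then occur.
It suffices to construct an equivariant $R^+/z^{m+1}$-linear chain map $\mu_\alpha$, defined on this skeleton, such that
\begin{equation}\label{eq:mu}
\OC_{1,b}(\CO(\alpha)\cap z^my)=\mu_\alpha(z^mv),\qquad\mu_\alpha\equiv\pm\,e_b\cup\alpha\cup d_b^*\pmod z.
\end{equation}

\emph{The domains.}
For $0<\tau<1$, let $\Sigma_\tau$ be the normalization of the cover
\[
w^p=\frac{(\zeta-\tau)^{1-b}}{\zeta+\tau}
\]
of the disc $|\zeta|\le1$, with $G$ acting on $w$ by the standard character.
The boundary points over $\zeta=\pm1$ are the distinguished inputs.
The point over $-\tau$ is an interior input carrying $\alpha$, and the point over $\tau$ is an interior output.
The weights of $G$ at these two points are $-u$ and $u/(1-b)$.

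As $\tau\to1$, the surface breaks along $p$ strips into the disc for $\CO$ and the disc for $\OC_{1,b}$.
The strips break simultaneously, as two do in the proof of the Cardy relation.
We let the two discs use the two factors of $EG\times EG$.
This end contributes $\OC_{1,b}(\CO(\alpha)\cap-)$.

As $\tau\to0$, the limit consists of the disc or discs for $\OC_{0,b}$, attached at their centers to the points over $\infty$ of the closed curve
\[
\Sigma^c\colon\quad w^p=\frac{(\zeta-1)^{1-b}}{\zeta+1}.
\]
For $b=0$ this is a sphere.
For $b=-1$ it is the hyperelliptic curve $y^2=1+8x^p$ with $x=1/w$.
We continue the family by replacing the nodes with gradient segments of a common length $\ell\in[0,\infty]$.

Choose consistent adapted data on the whole family, with the following properties.
\begin{itemize}
\item For $\tau\le1/8$ and for all $\ell$, the data do not depend on the intersection points over $|\zeta|\le1/2$ or on $\Sigma^c$.
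\item The Hamiltonian term vanishes on $\Sigma^c$.
\item At $\ell=\infty$, the data on $\Sigma^c$ depend only on the first factor $EG$, and the discs carry the data for $\OC_{0,b}$ over the second factor.
\end{itemize}

\emph{Transversality on the closed curve.}
A map from $\Sigma^c$ may be contained in $V$.
When the genus is positive, such a map need not be regular for any adapted data.
We therefore add an inhomogeneous term $\delta\nu$ that need not preserve $V$.
Here $\delta>0$ is small, and $\nu$ is generic and equivariant.
It is supported in an orbit of small discs in $\Sigma^c$, and in the corresponding region of $\Sigma_\tau$ over $|\zeta|<1/4$.
It vanishes for $\tau\geq1/8$, and at $\ell=\infty$ it depends only on the first factor $EG$.

This term may create negative intersections with $V$ inside its support.
For $\tau\le1/8$ and for all $\ell$, we count those solutions in a class $\beta$ that meet each $V_q$ at most $\beta\cdot V_q$ times over $|\zeta|>1/2$, with multiplicities.
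The data for such solutions range over a compact set, so their energy is bounded.
Where $\nu=0$ the condition is automatic.

We claim that, for small $\delta$, each of these solutions satisfies the same bound over $|\zeta|>1/3$.
Otherwise let $\delta\to0$ and pass to a Gromov limit, which is a stable solution for adapted data.
Choose a circle of radius between $1/4$ and $1/3$ over which the limit avoids $V$ and has no bubbles.
The part inside the circle has nonnegative intersection number with $V_q$.
So the part outside has intersection number at most $\beta\cdot V_q$, and the same holds for nearby solutions.
All their intersections outside the circle are positive, which proves the claim.

Thus our condition is open and closed, and the moduli spaces acquire no new ends.
The same limit argument shows that the classes of all components lie in $\mathrm{NE}$.
By unique continuation, a generic $\nu$ makes the component carrying it regular, and makes its evaluation maps transverse to any given constraints.
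The sphere bubbles are unaffected by $\nu$, so they still occur in codimension at least two.
The usual gluing theorem at a transverse interior node \cite[Chapter 10]{MS} matches the ends $\tau=0$ and $\ell=0$.

The end $\ell=\infty$ contributes $\mu_\alpha\circ\OC_{0,b}$, where $\mu_\alpha$ counts perturbed maps from $\Sigma^c$.
This proves the first identity in \eqref{eq:mu}.

\emph{The constant maps.}
Modulo $z$, only maps of area zero contribute to $\mu_\alpha$.
For $\delta=0$ these are the constant maps.
They form a clean moduli space $X$, with obstruction bundle $H^1(\Sigma^c,\cO)\otimes TX$.
For small $\delta$, the solutions are the zeros of a transverse section of this bundle over the Borel construction (cf.~\cite[Section 7.2]{MS}).
Hence $\mu_\alpha$ is, modulo $z$, the product of $\alpha\cup d_b^*$ with the equivariant Euler class.

For $b=0$ the bundle is zero.
For $b=-1$ the holomorphic forms are $x^{j-1}dx/y$ with $1\le j\le(p-1)/2$.
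So $H^1(\Sigma^c,\cO)$ has weights $-ju$, and the Euler class is $e_{-1}$.
\end{proof}

\begin{lemma}\label{lm:euler}
Up to a unit of $\F_p[u^{\pm1}]$, one has $e_{-1}=1+2B_{p-3}\,c_3(X)u^{-3}$.
\end{lemma}

\begin{proof}
Put $S_k=\sum_{j=1}^{(p-1)/2}j^{-k}\in\F_p$.
Up to a unit, $e_{-1}=\exp\bigl(-\sum_{k=1}^3S_k\sum_ih_i^k/(ku^k)\bigr)$.
We have $\sum h_i=0$ and $\sum h_i^3=3c_3(X)$.
Also $2S_2=\sum_{j=1}^{p-1}j^{-2}=0$, and
\[
S_3=\sum_{j=1}^{(p-1)/2}j^{p-4}=\frac{B_{p-3}(1/2)-B_{p-3}}{p-3}=\frac{2^{4-p}-2}{p-3}B_{p-3}=-2B_{p-3}.\qedhere
\]
\end{proof}

\subsection{End of the proof of Theorem \ref{th:modp}}\label{sc:compare}

For $v\in H^{2j}(X,\Z[1/N])$, put $x_v=\OC^{-1}(v)\in\HH_{3-2j}$.
Define an operator on $H^{\ev}(X,\F_p((z)))[u^{\pm1}]$ by
\[
Q_v(\alpha)=c_p^{-1}u^{-3(p-1)/2}\,\OC_{1,0}\bigl(\CO(\alpha)\cap x_v^{[p]}\bigr).
\]
For $h\in H^2$ one has $d_0^*(h^{\otimes p})=h^p-u^{p-1}h=-u^{p-1}h$.
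Therefore $d_0^*(v^{\otimes p})=(-u^{p-1})^jv$.
By \eqref{eq:diag} and Proposition \ref{pr:glue} with $b=0$, the operator $Q_v$ is integral, and
\begin{equation}\label{eq:Q}
Q_v\equiv\pm\,v\cup\pmod z
\end{equation}
with a sign independent of $v$.

In particular $Q_1$ is invertible.
So $\CO$ is injective on even classes, and $\OC_{1,0}$ maps onto the even classes.
The class $x_1$ is a volume form, so capping with $x_1^{\otimes p}$ identifies $\hH^{\ev}(\sZ)$ with $\hH^{\mathrm{odd}}(\sK)$.
By the Tate spectral sequence, their rank over $\F_p((z))[u^{\pm1}]$ is at most the rank of $\HH_{\mathrm{odd}}$, which is $\dim H$.
Hence both maps are isomorphisms in these parities.

Let $\xi$ be as in Proposition \ref{pr:B}, and write $\xi=\CO(\tilde\alpha)$.
The map $\int_X\circ\,\OC_{1,0}$ factors through the top cohomology of $\sK$, so it is a multiple of $\tr$.
The multiple is nonzero, because $\OC_{1,0}$ maps onto the even classes.
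By \eqref{eq:B2}, we can write $\tilde\alpha=s\alpha$ with $s\in\F_p((z))^\times u^\Z$, where
\[
\int_XQ_v(\alpha)=(\varepsilon_p/u)^{3-j}\int_X\OC(\lambda(x_v))\qquad(v\in H^{2j}).
\]
The right-hand side is integral.
By \eqref{eq:Q} and Poincar\'e duality, $\alpha$ is integral.
By the description of \eqref{eq:lambda} at $z=0$, its reduction modulo $z$ is, up to sign,
\[
\alpha_0(u)=\sum_{k=0}^3(\varepsilon/u)^k\,\frac{g_{p,k}}{g_{p,0}}.
\]
Here $g_{p,k}$ is the $H^{2k}$-component of $g_p$, and $\varepsilon=\pm\varepsilon_p$ accounts for the sign convention of Section \ref{sc:hodge}.

Put $y=\xi\cap x_1^{[p]}$.
Then $\OC_{1,0}(y)$ is a nonzero scalar multiple of $Q_1(\alpha)$, which reduces to $\pm\alpha_0$.
Apply $\OC_{1,-1}$ to the identity $\xi\cap y=\iota y$ of \eqref{eq:B1}.
By Proposition \ref{pr:glue} with $b=-1$, the left side is a scalar times an integral class with reduction $e_{-1}\alpha_0(u)^2$.
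By \eqref{eq:rename}, the right side is a scalar times an integral class with reduction $\alpha_0(u/2)$.
Both reductions have invertible $H^0$-components.
Dividing by these components and using Lemma \ref{lm:euler}, we obtain
\[
\alpha_0(u/2)=\bigl(1+2B_{p-3}\,c_3(X)u^{-3}\bigr)\,\alpha_0(u)^2.
\]
Write $\log\alpha_0=\sum_{k=1}^3l_ku^{-k}$ with $l_k\in H^{2k}(X,\F_p)$.
Then $(4-2)l_2=0$ and $(8-2)l_3=2B_{p-3}\,c_3(X)$.
This is Theorem \ref{th:modp} with $\eta_p=\varepsilon^{-3}$.\qed

\section{Proof of Theorem \ref{th:main}}\label{sc:main}

We show that the limit motive of $Y$ is mixed Artin--Tate, and use this to compare $\sL$ with the $\Phi_p$.
All motives and Chow groups have rational coefficients.

\subsection{Zero-cycles on the strata}

Let $\cY\to\overline C$ be the semistable model over $\overline\Q$, and let $Y_0$ be its special fiber.
We shrink $\overline C$ so that $K_\cY$ is linearly equivalent to a divisor supported on $Y_0$.
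For a variety $F$ over $\overline\Q$, put $A(F)=\mathrm{CH}_0(\widetilde F_\C)$, where $\widetilde F$ is a smooth projective model.

For any dlt model, the groups $A(F)$ of the strata $F$ of the special fiber form a chain complex $A_\bullet$, indexed by the cells of the dual complex $\Delta$.
The differentials are defined because the model has normal crossings at the generic point of each stratum.

\begin{lemma}\label{lm:zero}
The degree map $A_\bullet\to C_\bullet(\Delta,\Q)$ for $\cY$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Run a $(K_\cY+Y_0)$-minimal model program over $\overline C$, ending in a dlt model with $K+Y_0\sim_\Q0$ \cite{Fu1}.
We show that no step changes the homology of either complex.

Let $g\colon\cY'\to\mathcal T$ be the contraction in one step.
The canonical divisor is supported on the special fiber, and the special fiber is trivial on the contracted ray.
So some component of the special fiber is positive on that ray.
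In this situation, the strata of the next model are the birational transforms of the strata not contained in the exceptional locus, and the dual complex collapses onto the new one \cite[Theorem 19]{dFKX}.
We must show that the quotient of $A_\bullet$ formed by the strata inside the exceptional locus is acyclic.

Filter this quotient by the dimension of the image $g(F)$.
Since $-(K+Y_0)$ is $g$-ample, each map $F\to g(F)$ has connected fibers, by the vanishing theorem for log canonical centers \cite{Fu2}.
Its general fibers are log Fano, hence rationally connected \cite{Zh}.
Thus $A(F)\cong A(g(F))$.
The graded pieces are therefore sums, over subvarieties $F_0\subset\mathcal T$, of $A(F_0)$ tensored with the cellular complex of the strata whose image is $F_0$.

The collapse also holds over every open subset of $\mathcal T$.
Apply it over the complement of those images of strata that do not contain $F_0$, and again after removing $F_0$.
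The two relative cellular complexes are acyclic, and they differ exactly by the strata with image $F_0$.
So each graded piece is acyclic.

The dual complex has nonzero third cohomology, so the final model has a stratum that is a point.
Then all its minimal strata are points, and every stratum is a dlt log Calabi--Yau pair with a zero-dimensional stratum.
Such a pair is rationally connected \cite[Proposition 19]{KX}.
Hence the degree map is an isomorphism for the final model.
\end{proof}

\subsection{The limit motive}

Let $\Psi$ be Ayoub's nearby motive, for the parameter $z$, of the homological motive of $Y$.
It is a geometric motive over $\Q$.
The nearby motive functor is monoidal and commutes with duality \cite{Ay}.
Its Hodge realization gives the limit mixed Hodge structure, since that realization commutes with the six operations \cite{Tub}.

Let $\DM$ be the category of effective geometric motives over $\overline\Q$.
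Let $d_{\le m}$ be its thick subcategory generated by varieties of dimension at most $m$.
We use three known facts.
\begin{enumerate}
\item[(a)] An object lies in $\DM(1)$ if $\mathrm{CH}_0$ over $\C$ turns its weight complex into an acyclic complex \cite{BS}.
\item[(b)] $d_{\le m}\cap\DM(1)=d_{\le m-1}(1)$ \cite{Bo,BS}.
\item[(c)] $d_{\le1}$ is the bounded derived category of $1$-motives up to isogeny, compatibly with Hodge realizations \cite{BVK}.
\end{enumerate}

\begin{proposition}\label{pr:tate}
The motive $\Psi$ is mixed Artin--Tate.
\end{proposition}

\begin{proof}
It suffices to show that $\Psi$ is mixed Tate over $\overline\Q$.
Along an open stratum of codimension $m$ in $Y_0$, the sheaf of nearby cycles is locally the cohomological motive of $\mathbb G_m^m$ \cite{Ay,AIS}.
So the fiber of the specialization map $\Psi\to M(Y_0)$ is built from motives $M^c(U)(j)$, with $U$ open in a stratum and $1\le j\le3-\dim U$.
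In particular this fiber lies in $\DM(1)$, and $\Psi\in d_{\le3}$.

Let $M_\Delta=C_\bullet(\Delta)\otimes\Q(0)$.
Mapping each stratum to a point gives $M(Y_0)\to M_\Delta$.
By Lemma \ref{lm:zero} and (a), its fiber lies in $\DM(1)$.
So by (b), the fiber $P$ of $\Psi\to M_\Delta$ lies in $d_{\le2}(1)$.

The duality $D=(-)^\vee(3)[6]$ fixes $\Psi$ and takes $d_{\le2}(1)$ to $d_{\le2}$.
There are no nonzero maps from $\Q(3)$ to shifts of $\Q(0)$, so $DM_\Delta\to\Psi$ lifts to $P$.
By the octahedral axiom,
\[
P':=\mathrm{cone}(DM_\Delta\to P)\cong\mathrm{fib}(DP\to M_\Delta).
\]
The first description gives $P'\in\DM(1)$, and the second gives $P'\in d_{\le2}$.
By (b) and (c), $P'(-1)$ is a complex of $1$-motives.

The limit Hodge structure on $H^3(Y)$ is Hodge--Tate.
The other cohomology groups of $Y$ are of Tate type, as $h^{1,0}=h^{2,0}=0$.
So the realization of $P'$ has no odd weights, and the cohomology objects of $P'(-1)$ have no abelian part.
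Hence $P'$ is mixed Tate, and so is $\Psi$.
\end{proof}

Mixed Artin--Tate motives over $\Q$ carry a $t$-structure whose heart has cohomological dimension one \cite{DG}.
Let $M=H^3(\Psi^\vee)$.

\begin{lemma}\label{lm:real}
There is an isomorphism $M_{\dR}\cong H$ that respects the mixed Hodge structures, and carries the crystalline Frobenius of $M$ to $\Phi_p$ for almost all $p$.
\end{lemma}

\begin{proof}
The de Rham realization of a geometric motive over $\Q$ carries a Frobenius for almost all $p$, compatibly with morphisms and tensor products \cite{CLM}.

Let $\mathcal E\to C$ be an elliptic family with split multiplicative reduction at $o$ and $j$-invariant $1/z$.
Its Tate parameter is $z+O(z^2)$.
So its limit $H^1$ is $\Q(0)\oplus\Q(-1)$, as a Hodge structure and as a Frobenius module.
The same holds for the limit motive, because Kummer extensions are detected by their Hodge realization.

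Let $Z_0$ be the special fiber of a semistable model of $Y\times_C\mathcal E^3$, after a further root of $z$ if necessary.
Specialization, the K\"unneth formula and projection to $\Q(0)$ give a morphism from the cohomological motive of $Z_0$ to $M[-6]$.
On Hodge realizations it induces
\[
\pi\colon H^6(Z_0)\to H^3_{\lim}(Y)\otimes H^1_{\lim}(\mathcal E)^{\otimes3}\to H^3_{\lim}(Y).
\]
Let $\mathsf N$ be the logarithm of the monodromy.
Take the basis $f_0,\dots,f_3$ of $\mathrm{Sym}^3H^1_{\lim}(\mathcal E)$ with $f_j\in\Q(-j)$ and $\mathsf Nf_j=f_{j-1}$.
For every $v$, the class $\sum_j(-1)^j\mathsf N^jv\otimes f_j$ is invariant.
So $\pi$ is surjective, by the local invariant cycle theorem.

The map $\pi$ is also defined over $\Q$ in logarithmic de Rham cohomology, with target $H$.
It commutes with Frobenius, by functoriality of logarithmic crystalline cohomology.
Thus $M_{\dR}$ and $H$ are the same quotient of $H^6_{\dR}(Z_0)$, with all their structures.
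\end{proof}

\begin{proposition}\label{pr:c}
There are $c\in\Q$, $b\in H^2(X,\R)$ and $a\in\C^\times$ such that
\begin{align}
\sL&=a\cdot\exp\bigl(b-c\,\zeta(3)[\pt]\bigr)\cdot(\tpi)^{\deg/2}H,\label{eq:L}\\
\Phi_p&=\pm\exp\bigl(b_p+c\,r_p[\pt]\bigr)\circ p^{3-\deg/2}\label{eq:Phi}
\end{align}
for almost all $p$.
Here $b_p\in H^2(X,\Q_p)$, and $r_p\in\Q_p$ does not depend on $(X,Y)$.
\end{proposition}

\begin{proof}
The operators $\omega_i\cup$ are morphisms of limit Hodge structures, up to a Tate twist, and are rational in the de Rham realization.
A map between Artin motives that is rational in both the Betti and the de Rham realization is Galois equivariant.
Since $H^2$ generates $H$, all graded pieces of $M$ are sums of Tate twists of one character of order at most two.
Twisting by this character multiplies $\sL$ by a constant and $\Phi_p$ by a sign.
So we may assume that $M$ is mixed Tate over $\Q$.

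Let $U$ be the unipotent radical of the Tannakian group of mixed Tate motives over $\Q$, for the de Rham fiber functor.
The Hodge realization is fully faithful on this category \cite[Section 2]{DG}.
So the action of $U$ on $H$ commutes with every $\omega_i\cup$.
It is therefore multiplication by $\exp(\rho)$, for a graded homomorphism
\[
\rho=\rho_1+\rho_2+\rho_3\colon U\to H^2\oplus H^4\oplus H^6.
\]
Homomorphisms $U\to\mathbb G_a$ of degree $k$ form the group $K_{2k-1}(\Q)\otimes\Q$.
This is zero for $k=2$ and one-dimensional for $k=3$.
Let $\sigma$ be the generator for $k=3$ whose real period is $\zeta(3)$.
Then $\rho_2=0$ and $\rho_3=c\,\sigma\,[\pt]$ with $c\in\Q$.

The Betti structure of $M$ is $\gamma_\infty\cdot(\tpi)^{\deg/2-3}H$ for an element $\gamma_\infty\in U(\R)$ \cite[Section 2]{DG}, and $\sigma(\gamma_\infty)=\zeta(3)$.
Dualizing gives \eqref{eq:L}.
For almost all $p$, Frobenius is a tensor automorphism on the category generated by $M$ and the extension defined by $\sigma$.
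It is $p^{\mathrm{weight}/2}$ followed by a unipotent element $\gamma_p$.
This gives \eqref{eq:Phi} with $r_p=\sigma(\gamma_p)$, a number that depends only on that extension.
\end{proof}

Formula \eqref{eq:L} determines $c$, because $\zeta(3)\notin(\tpi)^3\Q$.

\subsection{End of the proof of Theorem \ref{th:main}}\label{sc:end}

By Theorem \ref{th:modp} and \eqref{eq:Phi}, every homological mirror pair satisfies
\begin{equation}\label{eq:final}
c\,r_p\equiv\eta_p\,\chi(X)\frac{B_{p-3}}3\pmod p
\end{equation}
for almost all $p$.
We use the quintic to eliminate the universal constants $r_p$ and $\eta_p$.

Let us check that it fits Definition \ref{df}.
By \cite[Theorem C]{GHHPS}, which is unconditional by \cite{GS}, there is a subcategory of its relative Fukaya category over $\Z[[T]]$ that becomes Morita equivalent over $\Q((T))$ to the orbifold
\[
\bigl[\{x_1\cdots x_5=\pm z(x_1^5+\dots+x_5^5)\}/\mu_5^3\bigr],\qquad z\in T+T^2\Z[1/5][[T]].
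\]
By \cite{BKR} we may replace the orbifold with a crepant resolution.

The equivalence descends to some $\Z[1/N]((z))$, by the following argument, which applies whenever $r=1$.
The field $\mathbb K=\bigcup_N\Z[1/N]((z))$ is henselian of characteristic zero, with completion $\Q((z))$.
So every finitely generated $\mathbb K$-subalgebra of $\Q((z))$ has a $\mathbb K$-point.
A Morita equivalence between smooth and proper algebras is given by a perfect bimodule, and spreads out to such a subalgebra.
It therefore exists over $\mathbb K$, and then over some $\Z[1/N]((z))$.

For the quintic, the known periods \cite{COGP,Ir11} give $c=\chi(X)=-200$.
So \eqref{eq:final} shows that $r_p\in\Z_p$ and $r_p\equiv\eta_pB_{p-3}/3$ for almost all $p$.
For an arbitrary homological mirror pair we conclude that
\[
(c-\chi(X))\,B_{p-3}\equiv0\pmod p
\]
for almost all $p$.
By Theorem \ref{th:B}, the numerator of $c-\chi(X)$ is divisible by infinitely many primes.
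Hence $c=\chi(X)$.

Since $\zeta(2)\in(\tpi)^2\Q$, formula \eqref{eq:L} now reads
\[
\sL=a\,e^b\,\widehat\Gamma_X\cdot(\tpi)^{\deg/2}H.
\]
Define $C(E)$ by $\pi_{C(E)}=a\,e^b\,\widehat\Gamma_X\cdot(\tpi)^{\deg/2}\ch(E)$.
Write $b=\sum_i(\log\gamma_i)\omega_i$, and divide $\Omega$ by $a$.
Then \eqref{eq:orbit} becomes \eqref{eq:gamma}.\qed

\section{Proofs of Corollaries \ref{cr:cycles} and \ref{cr:padic}}\label{sc:cor}

\subsection{Proof of Corollary \ref{cr:cycles}}

The isomorphism $C$ of Theorem \ref{th:main} has property (2) by construction.
It also has property (1).
Indeed, the limit of the polarization is a graded pairing on $H$ for which every $\omega_i\cup$ is skew-adjoint.
So it is a multiple of $\int_Xv^\vee\cup v'$, where $v^\vee=(-1)^{\deg/2}v$.
Property (1) then follows from Riemann--Roch and the identity $\widehat\Gamma_X^\vee\widehat\Gamma_X=(\tpi)^{\deg/2}\mathrm{td}(X)$.

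Identify $K^0(X)\otimes\Q$ with $H$ by the Chern character.
By (2), the map $C^{-1}C'$ is multiplication by a unit $f\in H$.
By (1), the class $f^\vee f$ is a constant.
So $f$ is a multiple of $\exp(b'+s[\pt])$ with $b'\in H^2(X,\Q)$ and $s\in\Q$.
By (3), the class
\[
e^b\,\widehat\Gamma_X\exp\bigl(\tpi\,b'+(\tpi)^3s[\pt]\bigr)
\]
is real.
Hence $b'=0$ and $s=0$, and $C'$ is a constant multiple of $C$.\qed

\subsection{Proof of Corollary \ref{cr:padic}}

Substitute $c=\chi(X)$ in \eqref{eq:Phi}.
The $p$-adic period of the extension defined by $\sigma$ is Coleman's value $\mathrm{Li}_3(1)=(1-p^{-3})^{-1}\zeta_p(3)$ \cite{Co,CU}.
The Frobenius entry $r_p$ is $1-p^{-3}$ times this period, so $r_p=\zeta_p(3)$.\qed

\begin{thebibliography}{GHHPS}

\bibitem[AGIS]{AGIS} M.~Abouzaid, S.~Ganatra, H.~Iritani and N.~Sheridan, \emph{The Gamma and Strominger--Yau--Zaslow conjectures: a tropical approach to periods}, Geom. Topol. 24 (2020).

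\bibitem[Ay]{Ay} J.~Ayoub, \emph{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique II}, Ast\'erisque 315 (2007).

\bibitem[AIS]{AIS} J.~Ayoub, F.~Ivorra and J.~Sebag, \emph{Motives of rigid analytic tubes and nearby motivic sheaves}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem[Ba]{Ba} H.~Bachmann, \emph{There are infinitely many non-Wolstenholme and non-Wieferich primes}, arXiv:2612.09531.

\bibitem[BLP]{BLP} S.~Bai, J.~H.~Lee and D.~Pomerleano, \emph{Arithmetic geometry of quantum connections on Calabi--Yau 3-folds}, arXiv:2601.01654.

\bibitem[BVK]{BVK} L.~Barbieri-Viale and B.~Kahn, \emph{On the derived category of 1-motives}, Ast\'erisque 381 (2016).

\bibitem[BV]{BV} F.~Beukers and M.~Vlasenko, \emph{Frobenius structure and $p$-adic zeta values}, arXiv:2302.09603.

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

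\bibitem[Bo]{Bo} M.~Bondarko, \emph{Intersecting the dimension and slice filtrations for motivic complexes}, Homology Homotopy Appl. 20 (2018).

\bibitem[BS]{BS} M.~Bondarko and V.~Sosnilo, \emph{On Chow-weight homology of geometric motives}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[BKR]{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001).

\bibitem[COGP]{COGP} P.~Candelas, X.~de la Ossa, P.~Green and L.~Parkes, \emph{A pair of Calabi--Yau manifolds as an exactly soluble superconformal theory}, Nuclear Phys. B 359 (1991).

\bibitem[COS]{COS} P.~Candelas, X.~de la Ossa and D.~van Straten, \emph{Local zeta functions from Calabi--Yau differential equations}, arXiv:2104.07816.

\bibitem[C\"U]{CU} A.~Chatzistamatiou and S.~\"Unver, \emph{On $p$-adic periods for mixed Tate motives over a number field}, Math. Res. Lett. 20 (2013).

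\bibitem[CR]{CR} W.~Chen and Y.~Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. 248 (2004).

\bibitem[Ch]{Ch} Z.~Chen, \emph{Quantum Steenrod operations and Fukaya categories}, arXiv:2405.05242.

\bibitem[CLM]{CLM} B.~Chiarellotto, C.~Lazda and N.~Mazzari, \emph{The filtered Ogus realisation of motives}, J. Algebra 527 (2019).

\bibitem[Co]{Co} R.~Coleman, \emph{Dilogarithms, regulators and $p$-adic $L$-functions}, Invent. Math. 69 (1982).

\bibitem[dFKX]{dFKX} T.~de Fernex, J.~Koll\'ar and C.~Xu, \emph{The dual complex of singularities}, Adv. Stud. Pure Math. 74 (2017).

\bibitem[DG]{DG} P.~Deligne and A.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[Fu1]{Fu1} O.~Fujino, \emph{Semi-stable minimal model program for varieties with trivial canonical divisor}, Proc. Japan Acad. Ser. A 87 (2011).

\bibitem[Fu2]{Fu2} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011).

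\bibitem[GHHPS]{GHHPS} S.~Ganatra, A.~Hanlon, J.~Hicks, D.~Pomerleano and N.~Sheridan, \emph{Integrality of mirror maps and arithmetic homological mirror symmetry for Greene--Plesser mirrors}, arXiv:2312.01949.

\bibitem[GPS]{GPS} S.~Ganatra, T.~Perutz and N.~Sheridan, \emph{Mirror symmetry: from categories to curve counts}, arXiv:1510.03839.

\bibitem[GS]{GS} S.~Ganatra and N.~Sheridan, \emph{The cyclic open--closed map and variations of Hodge structures}, arXiv:2511.04498.

\bibitem[Ho]{Ho} S.~Hosono, \emph{Central charges, symplectic forms, and hypergeometric series in local mirror symmetry}, Mirror symmetry V, AMS/IP Stud. Adv. Math. 38 (2006).

\bibitem[HK]{HK} O.~Hyodo and K.~Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994).

\bibitem[Ir09]{Ir09} H.~Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).

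\bibitem[Ir11]{Ir11} H.~Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier 61 (2011).

\bibitem[Ka]{Ka} D.~Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, Pure Appl. Math. Q. 4 (2008).

\bibitem[KKP]{KKP} L.~Katzarkov, M.~Kontsevich and T.~Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).

\bibitem[KY]{KY} M.~Kim and W.~Yang, \emph{Mirror symmetry, mixed motives, and $\zeta(3)$}, arXiv:1710.02344.

\bibitem[KX]{KX} J.~Koll\'ar and C.~Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. 205 (2016).

\bibitem[KMN]{KMN} A.~Krause, J.~McCandless and T.~Nikolaus, \emph{Polygonic spectra and TR with coefficients}, arXiv:2302.07686.

\bibitem[La]{La} T.~Lawson, \emph{Unwinding the relative Tate diagonal}, J. Topol. 14 (2021).

\bibitem[MS]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

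\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[PS]{PS} T.~Perutz and N.~Sheridan, \emph{Constructing the relative Fukaya category}, arXiv:2203.15482.

\bibitem[Re]{Re} S.~Rezchikov, \emph{Noncommutative Cartier formulae}, arXiv:2607.05360.

\bibitem[SW]{SW} P.~Seidel and N.~Wilkins, \emph{Covariant constancy of quantum Steenrod operations}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem[Sha]{Sha} I.~Shapiro, \emph{Frobenius map and the $p$-adic Gamma function}, J. Number Theory 132 (2012).

\bibitem[She]{Sh} N.~Sheridan, \emph{Constructing the big relative Fukaya category, and its open--closed maps}, arXiv:2511.01656.

\bibitem[Tub]{Tub} S.~Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, arXiv:2309.11999.

\bibitem[Ya24]{Ya24} Y.~Yamamoto, \emph{Period integrals of hypersurfaces via tropical geometry}, Int. Math. Res. Not. IMRN (2024), no.~15.

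\bibitem[Ya26]{Ya26} Y.~Yamamoto, \emph{Lifts of cycles in tropical hypersurfaces and the Gamma conjecture}, arXiv:2602.08666.

\bibitem[Zh]{Zh} Q.~Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
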